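\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{defn}{Definition}
\newtheorem*{conv}{Convention}
\newtheorem*{rem}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathfrak M}
\newcommand{\g}{\mathfrak g}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\sHom}{\mathcal Hom}
\newcommand{\sEnd}{\mathcal End}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\Hom}{Hom}
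\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Vect}{Vect}
\title{Virtual Classes of Moduli of Sheaves Satisfy\\ the Virasoro Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A conjecture going back to A.~Oblomkov, A.~Okounkov and R.~Pandharipande predicts that tautological integrals over moduli spaces of sheaves obey Virasoro constraints. We prove it, in particular for stable pairs on every smooth projective threefold and for stable sheaves on every smooth projective surface. The constraints come from a single relation on the universal representation of the quiver with one arrow.
\end{abstract}

\section*{Introduction}

A moduli space of sheaves on a smooth projective variety has a supply of tautological classes, the K\"unneth components of the Chern character of the universal sheaf. If the space carries a virtual fundamental class \cite{BF}, the integrals of polynomials in these classes are called descendent invariants. Donaldson invariants of surfaces are of this kind, and so are the Donaldson--Thomas and Pandharipande--Thomas invariants of threefolds \cite{MNOP,PT}. They are hard to compute one at a time, and one looks for relations which all of them obey. The Virasoro constraints are a conjectural system of such relations, modelled on those of Gromov--Witten theory.

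The constraints were found by Oblomkov, Okounkov and Pandharipande for stable pairs on $\PP^3$ \cite{Pa}. They were then conjectured for threefolds with only $(p,p)$-cohomology \cite{MOOP}, for simply connected threefolds \cite{Mo}, for sheaves on surfaces \cite{vB}, and for general moduli of sheaves and of pairs \cite{BLM}. The proofs known to us take one of two routes. The first starts from Gromov--Witten theory. It gives the constraints for stationary descendents on toric threefolds \cite{MOOP} and, from there, for Hilbert schemes of points on simply connected surfaces \cite{Mo}. The second uses wall-crossing to reduce to simpler moduli spaces. It covers curves, surfaces with $h^{0,1}=h^{0,2}=0$ \cite{BLM}, and quivers with relations \cite{Bo,LM}. Both routes need the variety to be of a special kind.

Our argument resembles the way in which Franzen finds relations on quiver moduli \cite{Fr}. He takes a fact of linear algebra which holds at every point, states it for the universal representation, and obtains the vanishing of a localized top Chern class. That class is a product of differences $t'-t$ of Chern roots. The derivation $t\mapsto t^{k+1}$ multiplies each such difference by $\sum_{a+b=k}t^at'^b$. This is why Virasoro operators preserve the relations of quiver moduli, as Lim and Moreira observed \cite{LM}.

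Both features have analogues for arbitrary moduli of sheaves, although no presentation of the cohomology is available there. The virtual class takes the part of the localized top Chern class. The obstruction theory is a family of representations of the quiver $\bullet\to\bullet$, and the fact of linear algebra is Cramer's rule. It implies that the divergence of every polynomial vector field on the shifted tangent complex has virtual integral zero (Theorem~\ref{stokes}). The Chern roots are replaced by the Atiyah class $\Phi$ of the universal sheaf. As the shifted tangent complex is an algebra of endomorphisms, $\Phi^{k+1}$ is a vector field on it, and its divergence is the trace of $\psi\mapsto\sum_{a+b=k}\Phi^b\psi\Phi^a$.

This leads to our main result, Theorem~\ref{main}: the Virasoro constraints hold for projective moduli spaces of sheaves, complexes or pairs with their standard perfect obstruction theory, on any smooth projective variety. We only require that some determinant line bundle be ample, as it is for the moduli spaces constructed by geometric invariant theory. In particular, the conjectures of \cite{Pa,MOOP,Mo} are true for all descendents, and the threefold need not be simply connected. As applications, we show that the tautological relations of unobstructed moduli spaces are stable under Virasoro derivations, and we identify Verlinde numbers with Segre numbers in any rank on varieties with only $(p,p)$-cohomology.

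Regarding Hodge cohomology as functions on the shifted tangent bundle, which acts on sheaves through the Atiyah class, is an idea of Kapranov and Markarian \cite{Ka,Mk}. To use it for a virtual class, we have to keep the derived structure of the moduli space. We compare the outcome with the usual virtual class by the derived deformation to the normal cone \cite{KR}. Tang has used that deformation in a related way to study Hodge cycle classes \cite{Ta}.

Section~1 introduces the moduli spaces and the operators. The relation for virtual classes is the subject of Section~2, and Theorem~\ref{main} is deduced from it in Section~3. The applications are collected in Section~4.

\section{Moduli of sheaves and their descendents}

\begin{conv}
We work over $\C$ and fix a smooth connected projective variety $X$ of dimension $d$. Every projection along $X$ is called $\pi$. All functors, including symmetric and exterior powers, are derived, and all signs follow the Koszul rule. For a derived stack $M$, we write $M^\cl$ for the classical truncation and $\LL_M$, $\TT_M$ for the cotangent and tangent complexes.
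\end{conv}

A perfect complex $E$ on a smooth projective variety $Z$ has an Atiyah class $\At(E):E\to E\otimes\Omega_Z[1]$ \cite{Il}. We identify the algebra $\bigoplus H^q(Z,\Omega^p_Z)$ with $H^*(Z,\C)$, scaled so that $\ch(E)=\tr\exp\At(E)$, and call $p$ the \textbf{holomorphic degree}. On a product, the Atiyah class is the sum of its components along the factors. We use the following facts \cite{TV}, \cite[Section~3 and Appendix~A]{STV}.

\begin{thm}[To\"en--Vaqui\'e, Sch\"urg--To\"en--Vezzosi]\label{tv}
Perfect complexes on $X$ form a derived stack $\Perf(X)$ which is locally geometric and locally of finite presentation. Let $E$ be the universal complex.
\begin{enumerate}
\item There is an isomorphism $\TT_{\Perf(X)}[-1]\cong\pi_*\sEnd(E)$. Under it, the tangent map of a morphism $Z\to\Perf(X)$ is the component along $Z$ of the Atiyah class of the corresponding complex on $Z\times X$.
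\item The tangent map of the determinant morphism from $\Perf(X)$ to the derived Picard stack is the trace.
\end{enumerate}
\end{thm}

Fix a perfect complex $V$ on $X$. The derived stack of pairs $V\to E$ is the total space of $\pi_*\sHom(V,E)$ over $\Perf(X)$. Let $q:E\to C$ be the map to the cone of the universal pair. The complex $\TT[-1]$ of this stack is the fibre of $\pi_*\sEnd(E)\to\pi_*\sHom(V,E)$, that is, $\pi_*\sHom(C,E)$. It maps to $\pi_*\sEnd(E)$ by $\psi\mapsto\psi q$.

\begin{defn}
A \textbf{moduli space} is a derived scheme $M$ obtained in one of the following ways from a stack $\MM$ of complexes $E$ with a fixed Chern character.
\begin{itemize}
\item[(S)] $\MM$ is open in $\Perf(X)$. Its points satisfy $\ch(E)\neq0$, $\Hom(E,E)=\C$ and $\Ext^i(E,E)=0$ for $i\neq0,1,2$. We let $M$ be the rigidification of $\MM$ by $\mathbb G_m$.
\item[(D)] $\MM$ is open in the derived fibre of the determinant over a fixed line bundle. Its points have rank $r\neq0$, and the trace-free groups $\Ext^i(E,E)_0$ vanish for $i\neq1,2$. We let $M$ be the rigidification of $\MM$ by the $r$-th roots of unity.
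\item[(P)] $M=\MM$ is open in the stack of pairs $V\to E$. Its points satisfy $\Ext^i(C,E)=0$ for $i\neq1,2$.
\end{itemize}
In each case we require $M^\cl$ to be projective, with an ample line bundle that descends from $\det\pi_*(E\otimes w)$ for some $w\in K(X)$.
\end{defn}

The last requirement holds for Gieseker moduli spaces without strictly semistable sheaves, for Quot schemes and for spaces of stable pairs, because their polarizations are determinant line bundles by construction (cf.\ \cite{HL,PT}). It ensures that the ample bundle extends to $M$. By Serre vanishing for the homotopy sheaves of $\OO_M$, the sections of a high power extend as well. Thus $M$ has a closed immersion into a projective space.

The conditions on $\Ext$ groups say that $M$ is quasi-smooth. Hence it has a virtual class $[M]^\vir$ in the Chow group of $M^\cl$. This is the usual virtual class, since on a projective scheme that class depends only on the $K$-theory class of the obstruction theory \cite{Si}.

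\begin{defn}
The \textbf{descendent algebra} $\DD$ is the free supercommutative algebra on symbols $\tau_a(\gamma)$ with $a\geq0$, which are linear in $\gamma\in H^*(X,\C)$ and have the parity of $\gamma$. The \textbf{realization} of $\tau_a(\gamma)$ on a family $E$ is
\[
a!\,\pi_*\big(\ch_{a+d-p}(E)\,\gamma\big)\qquad\text{for }\gamma\in H^{p,*}(X).
\]
\end{defn}

In the notation of \cite{BLM}, we have $\tau_a(\gamma)=a!\ch^{\mathrm H}_a(\gamma)$. Over a smooth projective base, $\tau_a(\gamma)/a!$ is realized by the part of $\pi_*(\ch(E)\gamma)$ of holomorphic degree $a$.

By a \textbf{test family} we mean a morphism $z:Z\to\MM$ from a smooth projective variety. A gerbe on a smooth projective variety, banded by $\mathbb G_m$ or by roots of unity, becomes trivial on a smooth generically finite cover. So there are test families $Z_i$ and rational numbers $m_i$ such that $\sum m_i[Z_i]$ pushes forward to $[M]^\vir$. If the realization of $D\in\DD$ comes from $H^*(M^\cl,\C)$, then
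\begin{equation}\label{test}
\int_{[M]^\vir}D=\sum_i m_i\int_{Z_i}D.
\end{equation}

We turn to the operators. For $k\geq-1$ and $\alpha\in H^{0,*}(X)$, define superderivations of $\DD$ by
\[
R_k\,\tau_a(\gamma)=a\,\tau_{a+k}(\gamma),\qquad R_{-1}[\alpha]\,\tau_a(\gamma)=a\,\tau_{a-1}(\alpha\gamma).
\]
Let $\Delta$ be the diagonal of $X$, and write $\Delta_*\td(X)=\sum_s\gamma_s\otimes\gamma'_s$ with $\gamma_s\in H^{p_s,*}(X)$. Put
\[
T_{a,b}=\sum_s(-1)^{d-p_s}\tau_a(\gamma_s)\tau_b(\gamma'_s),\qquad
T^V_{a,b}=T_{a,b}-\delta_{a,0}\,\tau_b\big(\ch(V^\vee)\td(X)\big).
\]
Finally, let $\sum_s\alpha_s\otimes\alpha'_s$ be the component of $\Delta_*1$ in $H^{0,*}(X)\otimes H^{d,*}(X)$.

\begin{defn}
The \textbf{Virasoro operators} are $L_k=R_k+\sum_{a+b=k}T_{a,b}$ and their variants
\begin{align*}
L_{\mathrm{wt}_0}(D)&=\sum_{k\geq-1}\frac{(-1)^k}{(k+1)!}\,L_k\big(R_{-1}^{k+1}D\big),\\
L_k^{\det}(D)&=L_k(D)-\frac1r\sum_sR_{-1}[\alpha_s]\big(\tau_{k+1}(\alpha'_s)\,D\big),\\
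L_k^V(D)&=R_k(D)+\sum_{a+b=k}T^V_{a,b}\,D.
\end{align*}
\end{defn}

These operators are taken from \cite{BLM,Mo}. In types (D) and (P), every descendent is realized on $M^\cl$. In type (S), this is true for the elements of the kernel of $R_{-1}$, which contains the image of $L_{\mathrm{wt}_0}$ \cite{BLM}.

\section{A tautological relation for the virtual class}

In this section, $M$ is any quasi-smooth closed derived subscheme of $Y=\PP^m$, of virtual dimension $n\geq0$. Enlarging $m$, we assume that $c=m-n$ is positive and that $M^\cl\neq Y$.

\subsection{Hodge cohomology and virtual classes}

There are a vector bundle $N$ of rank $c$ on $M$ and a fibre sequence
\begin{equation}\label{conormal}
N^\vee\to\Omega_Y|_M\to\LL_M.
\end{equation}
The normal cone $\mathcal C$ of $M^\cl$ in $Y$ lies in $N$. Let $\varpi:\PP(N\oplus\OO)\to M$ be the bundle of lines and $Q$ its universal quotient bundle. By \cite{BF} and \cite[Proposition~3.3]{Fu},
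\begin{equation}\label{virclass}
[M]^\vir=\varpi_*\big(c_c(Q)\cap[\PP(\mathcal C\oplus1)]\big).
\end{equation}

Put $H^{p,q}(M)=H^q(M,\Lambda^p\LL_M)$. A class $\beta\in H^{n,n}(M)$ can be integrated over any smooth projective $n$-fold $Z$ mapping to $M$. The result depends only on the push-forward of $[Z]$, because a birational modification of $Z$ factors through a resolution of its image. A principal divisor on a subvariety is the push-forward of a principal divisor on a resolution, so $\beta$ has integral zero over it. Thus $\beta$ can be integrated over classes in the Chow group, and in particular over $[M]^\vir$.

We need the deformation to the normal cone in the following form \cite[Section~4.1]{KR}, where we have extended the family trivially from $\mathbb A^1$ to $\PP^1$.

\begin{thm}[Khan--Rydh]\label{kr}
There are a derived scheme $\mathcal D$ and a quasi-smooth closed immersion $j:M\times\PP^1\to\mathcal D$ over $Y\times\PP^1$, whose formation commutes with derived base change in $Y$. Over $\PP^1-\{0\}$, the map $j$ is the constant family with fibre $M\to Y$. Its derived fibre over $0$ is the zero section $M\to N$.
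\end{thm}

Where $M$ is the derived zero locus of $f_1,\dots,f_c$, the part of $\mathcal D$ over $\mathbb A^1$ is given by the equations $ty_i=f_i$ in $Y\times\mathbb A^1\times\mathbb A^c$. So the closure of $Y\times(\PP^1-\{0\})$ in $\mathcal D^\cl$ is the classical deformation space of \cite[Chapter~5]{Fu}, with special fibre $\mathcal C\subseteq N$.

\subsection{Polynomial vector fields}

Let $\g$ be a perfect complex on a derived stack $\MM$, and let $S=\bigoplus_a\Sym^a(\g^\vee)$.

\begin{defn}
The \textbf{functions} and \textbf{vector fields} on $\g$ are the elements of
\[
\Fun(\g)=\bigoplus_aH^*(\MM,\Sym^a\g^\vee)\quad\text{and}\quad
\Vect(\g)=\bigoplus_aH^*(\MM,\Sym^a\g^\vee\otimes\g).
\]
\end{defn}

Let $\partial:S\to S\otimes\g^\vee$ be the $\OO$-linear derivation which extends the identity of $\g^\vee$. Contraction with $\partial$ lets a vector field $\eta$ act on functions as a derivation. The \textbf{Jacobian} $\partial\eta$ is an $S$-linear endomorphism of $S\otimes\g$, and its trace is the \textbf{divergence} $\dv\eta\in\Fun(\g)$.

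These constructions use only tensor products, duals and symmetrizers in the homotopy category of perfect complexes. Hence the formal rules of calculus on a super vector space apply. We need three of them.
\begin{itemize}
\item[(a)] If $f$ and $\eta$ are even, then $\dv(f\eta)=\eta(f)+f\dv\eta$.
\item[(b)] If $\alpha\in H^*(\MM,\g)$ is a constant vector field and $f$ is a function of the same parity, then $\dv(\alpha f)=\alpha(f)$.
\item[(c)] Let $\g=\g'\oplus\g''$ and accordingly $\eta=\eta'+\eta''$. If the derivative of $\eta''$ in the direction of $\g''$ vanishes, then $(\dv\eta)|_{\g'}=\dv(\eta'|_{\g'})$.
\end{itemize}
The first two follow from the Leibniz rule. The third holds because the trace of a block matrix is the sum of the traces of its diagonal blocks.

For $\g=\TT_M[-1]$, we have $\Sym^p\g^\vee=\Lambda^p\LL_M[p]$, and therefore
\[
\Fun(\TT_M[-1])=\bigoplus_{p,q}H^{p,q}(M).
\]
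The integral of a function over $[M]^\vir$ means that of its $(n,n)$-component. Up to a shift and a sign, the divergence is induced by the contraction $\Lambda^{p+1}\LL_M\otimes\TT_M\to\Lambda^p\LL_M$, which is adjoint to the comultiplication $\Lambda^{p+1}\LL_M\to\Lambda^p\LL_M\otimes\LL_M$.

\subsection{The relation on the universal representation}

Let $F\to G\to L$ be a fibre sequence of connective perfect complexes, with $F$ a vector bundle of rank $c$. Then $\Lambda^{c+p}G$ has a natural filtration with graded pieces $\Lambda^iF\otimes\Lambda^{c+p-i}L$ \cite{Il}. As $\Lambda^iF=0$ for $i>c$, its deepest step is a morphism
\[
\kappa:\det F\otimes\Lambda^pL\to\Lambda^{c+p}G.
\]
This morphism is natural in the sequence and commutes with pull-back. Its composite with $\det F\otimes\Lambda^pG\to\det F\otimes\Lambda^pL$ is the exterior product.

\begin{lem}\label{cramer}
If $G$ is a vector bundle of rank $m=c+n$, then the composite
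\[
\det F\otimes\Lambda^{n+1}L\longrightarrow\det F\otimes\Lambda^nL\otimes L\xrightarrow{\ \kappa\otimes1\ }\det G\otimes L
\]
is zero.
\end{lem}

\begin{proof}
The map $\sigma:F\to G$ is a representation of the quiver $\bullet\to\bullet$. It is pulled back from the universal representation over the smooth stack $[\Hom(\C^c,\C^m)/\mathrm{GL}_c\times\mathrm{GL}_m]$, and we may work there. The universal map is injective outside its degeneracy locus, hence injective as a map of sheaves. So $L$ is the cokernel sheaf.

The source of our composite lies in degrees $\leq0$ and the target is a sheaf. The composite is therefore determined by its effect on the zeroth cohomology sheaf, which is a quotient of $\det F\otimes\Lambda^{n+1}G$. Let $g_1,\dots,g_c$ be the images of a local basis of $F$, and let $g_{c+1},\dots,g_{m+1}$ be local sections of $G$. Since $\Lambda^{m+1}G=0$, we have Cramer's rule
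\[
\sum_{i=1}^{m+1}(-1)^i\,(g_1\wedge\dots\wedge\widehat{g_i}\wedge\dots\wedge g_{m+1})\otimes g_i=0.
\]
In $\det G\otimes L$, the terms with $i\leq c$ vanish. The sum of the others is, up to sign, the value of the composite on the given sections.
\end{proof}

Apply this to \eqref{conormal}. If $\beta\in H^{n,n}(M)$ is the $(n,n)$-component of a divergence, we get
\begin{equation}\label{relation}
\kappa(\beta)=0\quad\text{in }H^n(M,\det N\otimes\Omega^m_Y|_M).
\end{equation}
It matters that \eqref{relation} holds on $M$ and not merely on $M^\cl$. If $M$ is the derived zero locus of the zero section of a bundle $N$ on a smooth variety, then $\kappa$ vanishes on $M^\cl$, while the virtual class is the top Chern class of $N$.

\begin{thm}\label{stokes}
Every vector field $\eta$ on $\TT_M[-1]$ satisfies $\int_{[M]^\vir}\dv\eta=0$.
\end{thm}

\begin{proof}
We show that \eqref{relation} implies $\int_{[M]^\vir}\beta=0$. To this end, we push $\beta$ forward along the map $j$ of Theorem~\ref{kr} and compare two fibres.

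\emph{Step 1: the dualizing sheaf.} Let $\mathcal N$ be the normal bundle of $j$. The complex $j_*\OO$ is locally a Koszul complex. Its dual therefore has the form $j_*\omega[-c]$, where $\omega=j^!\OO[c]$ is a line bundle on $M\times\PP^1$ whose formation commutes with derived base change.

Locally on $Y$, the map $j$ is a base change of the corresponding map for $\{0\}\subseteq\mathbb A^c$. The latter is an embedding of smooth varieties, for which $\omega\cong\det\mathcal N$. Hence $\omega\otimes\det\mathcal N^\vee$ is trivial on $M'\times\PP^1$ for the members $M'$ of an open cover of $M$, and so it is pulled back from $M$. Over $0\in\PP^1$, it is trivialized by the Koszul resolution of the zero section of $N$. We extend this trivialization to an isomorphism $\omega\cong\det\mathcal N$ on $M\times\PP^1$.

\emph{Step 2: the push-forward.} Pull $\beta$ back to $M\times\PP^1$, and apply $\kappa$ for the sequence $\mathcal N^\vee\to j^*\LL_{\mathcal D}\to\LL_{M\times\PP^1}$. This gives an element of
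\[
H^n(M\times\PP^1,\det\mathcal N\otimes j^*\Lambda^m\LL_{\mathcal D})
\cong\Hom(j_*\OO,\Lambda^m\LL_{\mathcal D}[m]),
\]
and hence a class with supports $\theta\in H^m_{M\times\PP^1}(\mathcal D,\Lambda^m\LL_{\mathcal D})$. By naturality of $\kappa$, its pull-back $\theta_t$ to a fibre $\mathcal D_t$ results from the same construction for $M\to\mathcal D_t$. Thus \eqref{relation} gives $\theta_1=0$.

On $\mathcal D_0=N$, the class $\beta$ extends to $\varpi^*\beta$. Since $\kappa$ is compatible with the exterior product, we get $\theta_0=\pm\vartheta\cdot\varpi^*\beta$. Here $\vartheta\in H^c_M(N,\Lambda^c\LL_N)$ is obtained from $1\in H^{0,0}(M)$ as $\theta_0$ is from $\beta$. The class $\vartheta$ commutes with base change in $M$. Over a smooth projective base, it is the cycle class of the zero section, with local symbol $dy_1\cdots dy_c/y_1\cdots y_c$. In $\PP(N\oplus\OO)$, the zero section is the regular zero locus of a section of $Q$. So $\vartheta$ maps to $c_c(Q)$ there, up to a non-zero constant which depends only on $c$.

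\emph{Step 3: the comparison.} Let $B$ be the classical blow-up of $Y\times\PP^1$ in $M^\cl\times\{0\}$. Its fibre over $0$ is the sum of the divisors $\PP(\mathcal C\oplus1)$ and $\widetilde Y$, where $\widetilde Y$ is the blow-up of $Y$ in $M^\cl$. The open set $B-\widetilde Y$ is the classical deformation space, so it maps to $\mathcal D$. Choose a projective resolution $W\to B$ which is an isomorphism over $\PP^1-\{0\}$, and let $U\subseteq W$ be the preimage of $B-\widetilde Y$.

The preimage of $M\times\PP^1$ in $U$ is complete, hence closed in $W$. By excision, the pull-back of $\theta$ to $U$ defines a class $\theta_W\in H^{m,m}(W)$. Let $\sum e_iW_i$ be the fibre of $W$ over $0$. It is linearly equivalent to the fibre $Y$ over $1$, whence
\[
\sum_ie_i\int_{W_i}\theta_W=\int_Y\theta_1=0.
\]
If $W_i$ maps into $\widetilde Y$, it misses $U$ and contributes nothing. Suppose that $W_i$ maps into $\PP(\mathcal C\oplus1)$. A resolution of $W_i$ then maps to $M$, and it carries a section of the pull-back of $\PP(N\oplus\OO)$. By Step~2, its contribution is $\int_{W_i}c_c(Q)\,\varpi^*\beta$, up to a non-zero constant independent of $i$. The sum of the cycles $e_i[W_i]$ over these components pushes forward to $[\PP(\mathcal C\oplus1)]$. Now \eqref{virclass} yields $\int_{[M]^\vir}\beta=0$.
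\end{proof}

\section{The virtual class satisfies the Virasoro constraints}

We return to the moduli spaces of Section~1.

\begin{thm}\label{main}
Let $M$ be a moduli space on a smooth projective variety $X$, and let $D\in\DD$.
\begin{enumerate}
\item If $M$ is of type \textup{(S)}, then $\int_{[M]^\vir}L_{\mathrm{wt}_0}(D)=0$.
\item If $M$ is of type \textup{(D)}, then $\int_{[M]^\vir}L^{\det}_k(D)=0$ for all $k\geq-1$.
\item If $M$ is of type \textup{(P)}, then $\int_{[M]^\vir}L^V_k(D)=0$ for all $k\geq0$.
\end{enumerate}
\end{thm}

\begin{rem}
The theorem concerns ordinary virtual classes. We make no claim about the classes attached to moduli spaces with strictly semistable objects, or about those on Calabi--Yau fourfolds.
\end{rem}

We begin with some reductions. All the operators are even, so we may assume that $D$ is even. We may also assume that the virtual dimension is non-negative. The gerbe $\rho:\MM\to M$ satisfies $\rho_*\OO=\OO$, so $\TT_M[-1]$ and $\rho^*\TT_M[-1]$ have the same functions and vector fields. By Theorem~\ref{stokes} and \eqref{test}, it is enough to find a vector field on $\rho^*\TT_M[-1]$ whose divergence agrees with the integrand \emph{on every test family}.

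\subsection{Descendents as polynomial functions}

In types (S) and (D), put $C=E$ and $q=\mathrm{id}$. In all three types, let
\[
\g=\pi_*\sHom(C,E).
\]
Then $\TT_\MM[-1]$ is $\g$ in types (S) and (P), and it is the trace-free summand $\g_0$ in type (D). The tangent map of a test family $z:Z\to\MM$ gives a homomorphism
\[
z^*:\Fun(\g)\to\Fun(\TT_Z[-1])=H^*(Z,\C).
\]

The identity of $\g$ is adjoint to a morphism $\varphi:C\to\g^\vee\otimes E$. We view it as a morphism from $C$ to $E$ with coefficients in $S=\Sym(\g^\vee)$, and we put $\Phi=\varphi q$. Conversely, every morphism from $C$ to $E$ with coefficients in $S$ is a vector field on $\g$. Define
\[
\xi_k=\Phi^k\varphi\in\Vect(\g)\qquad(k\geq0).
\]
In types (S) and (D), we also have the constant vector fields $\alpha\cdot\mathrm{id}_E$ for $\alpha\in H^*(X,\OO_X)$. We denote them by $\alpha$ and put $\xi_{-1}=1$.

Let $A:E\to E\otimes\Omega_X[1]$ be the Atiyah class of $E$ along $X$. It comes from a natural transformation which is linear over complexes pulled back from $\MM$. Consequently, $A$ commutes with $\Phi$. Consider the even elements
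\[
P_a=\tr\big(\Phi^a\exp(A)\big)\in\Fun(\g)\otimes H^*(X,\C).
\]
Sending $\tau_a(\gamma)$ to $\int_XP_a\gamma$ defines a homomorphism $\DD\to\Fun(\g)$, written $D\mapsto\widehat D$.

\begin{lem}\label{realize}
For every test family $z$, the class $z^*\widehat D$ is the realization of $D$.
\end{lem}

\begin{proof}
Let $E_Z$ be the complex on $Z\times X$. By Theorem~\ref{tv}, its Atiyah class is $z^*\Phi+A$. The two summands commute, so $\ch(E_Z)=\sum_az^*P_a/a!$. The $a$-th term has holomorphic degree $a$ along $Z$.
\end{proof}

\begin{lem}\label{derive}
We have $\xi_k(\widehat D)=\widehat{R_kD}$. In types \textup{(S)} and \textup{(D)}, we also have
\[
\alpha(\widehat D)=\widehat{R_{-1}[\alpha]D}\qquad\text{and}\qquad
\tr(\xi_k)=\sum_s\alpha_s\,\widehat{\tau_{k+1}(\alpha'_s)}.
\]
\end{lem}

\begin{proof}
The derivative of $\Phi$ along a vector field $\eta$ is $\eta q$, and that of $A$ is zero. As the trace is cyclic and $\Phi$ commutes with $A$, we get
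\[
\eta(P_a)=a\tr\big(\eta q\,\Phi^{a-1}\exp(A)\big).
\]
This equals $aP_{a+k}$ for $\eta=\xi_k$ and $aP_{a-1}\alpha$ for $\eta=\alpha$. The first two formulas follow, because both sides are derivations. Finally, $\tr(\xi_k)=\tr(\Phi^{k+1})$ is the component of $P_{k+1}$ in $\Fun(\g)\otimes H^{0,*}(X)$. The diagonal acts as the identity correspondence, so this component is $\sum_s\alpha_s\int_XP_{k+1}\alpha'_s$.
\end{proof}

\begin{lem}\label{diverge}
For every test family $z$, the class $z^*\dv\xi_k$ is the realization of $\sum_{a+b=k}T_{a,b}$ in types \textup{(S)} and \textup{(D)}, and of $\sum_{a+b=k}T^V_{a,b}$ in type \textup{(P)}.
\end{lem}

\begin{proof}
For $k=-1$, both sides vanish. For $k\geq0$, the Jacobian of $\xi_k=(\varphi q)^k\varphi$ is
\[
\psi\longmapsto\sum_{a+b=k}(\varphi q)^b\,\psi\,(q\varphi)^a.
\]
Let $t_{a,b}$ be the trace of the summand indexed by $(a,b)$. If $a>0$, that summand factors through $\psi\mapsto\psi q$. By cyclicity, $t_{a,b}$ is then the trace of $\psi\mapsto\Phi^b\psi\Phi^a$ on $S\otimes\pi_*\sEnd(E)$. If $C=E$, this description also holds for $a=0$.

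To compute this trace, we separate the two copies of $E$. Let $E_1,E_2$ be the two pull-backs of $E_Z$ to $Z\times Z\times X$, and put $H=\pi_*\sHom(E_1,E_2)$. The Atiyah class along $Z\times Z$ is defined by the first-order neighbourhood of the diagonal of $Z\times Z$, so it commutes with $\pi_*$. By the Leibniz rule, $\At(H)=\lambda-\mu$. Here $\lambda$ is composition with $z^*\Phi$ on $E_2$, and $\mu$ is composition with $z^*\Phi$ on $E_1$. These two operators commute. Hence the component of $\ch(H)$ in $H^*(Z\times Z,\Omega_Z^a\boxtimes\Omega_Z^b)$ is
\[
\frac{(-1)^a}{a!\,b!}\tr(\lambda^b\mu^a).
\]
On the other hand, the Grothendieck--Riemann--Roch theorem gives
\[
\ch(H)=\sum_s\pi_*\big(\ch(E_Z^\vee)\gamma_s\big)\boxtimes\pi_*\big(\ch(E_Z)\gamma'_s\big).
\]
The same component of this expression is
\[
\frac1{a!\,b!}\sum_s(-1)^{a+d-p_s}\,\tau_a(\gamma_s)\boxtimes\tau_b(\gamma'_s).
\]
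Restricting to the diagonal $Z\subseteq Z\times Z$, we find that $z^*t_{a,b}$ realizes $T_{a,b}$.

There remains the case $a=0$ in type (P). We repeat the computation with $C_1$ in place of $E_1$. The component with $a=0$ does not involve the Atiyah class of $C_1$. As $\ch(C)=\ch(E)-\ch(V)$, we find that $z^*t_{0,b}$ realizes $T^V_{0,b}$.
\end{proof}

Rule (a) and the three lemmas show that, for even $D$,
\begin{equation}\label{key}
z^*\dv(\widehat D\,\xi_k)\ \text{ realizes }\
\begin{cases}L_k(D)&\text{in types (S) and (D)},\\ L_k^V(D)&\text{in type (P)}.\end{cases}
\end{equation}

\subsection{Passing to the moduli space}

The three variants of the operators correspond to the three ways in which $\g$ is related to the tangent complex of $M$.

\begin{proof}[Proof of Theorem~\ref{main}]
In type (P), we have $\g=\TT_M[-1]$. By \eqref{key}, the vector field $\widehat D\xi_k$ has the required divergence.

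In type (D), we have $\rho^*\TT_M[-1]=\g_0$ and $\g=\g_0\oplus\big(H^*(X,\OO_X)\otimes\OO_\MM\big)$. The projection to the second summand is $\frac1r\tr$. Hence the vector field
\[
\eta=\widehat D\,\Big(\xi_k-\frac1r\tr(\xi_k)\Big)
\]
takes values in $\g_0$. By \eqref{key}, Lemma~\ref{derive} and rule (b), the class $z^*\dv\eta$ realizes $L_k^{\det}(D)$. The map $z^*$ factors through restriction to $\g_0$. By rule (c), the vector field $\eta|_{\g_0}$ has the required divergence.

In type (S), the complex $\rho^*\TT_M[-1]$ is the cone of the unit $\OO_\MM\to\g$. Choose $\gamma\in H^{p,p}(X)$ with $\int_X\ch(E)\gamma\neq0$. The linear function $\widehat{\tau_1(\gamma)}$ is a morphism $\g\to\OO_\MM$, and its composite with the unit is the nowhere vanishing function $\widehat{\tau_0(\gamma)}$. So $\g=\g'\oplus\OO_\MM$ with $\g'\cong\rho^*\TT_M[-1]$. Consider the finite sum
\[
\eta=\sum_{k\geq-1}\frac{(-1)^k}{(k+1)!}\,\widehat{R_{-1}^{k+1}D}\;\Phi^{k+1}.
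\]
By \eqref{key}, the class $z^*\dv\eta$ realizes $L_{\mathrm{wt}_0}(D)$. The derivative along the unit acts as $R_{-1}$ on descendents and sends $\Phi^{k+1}$ to $(k+1)\Phi^k$. Applied to $\eta$, it gives a telescoping sum with value zero. Since we are in characteristic zero, $\eta$ does not depend on the coordinate of the summand $\OO_\MM$, and neither does $\dv\eta$. By rule (c), the function $\dv\eta$ is then the pull-back of $\dv(\eta'|_{\g'})$ along $\g\to\g'$. Thus $\eta'|_{\g'}$ has the required divergence.
\end{proof}

\section{Examples}

\subsection{Stable pairs on threefolds}

Let $d=3$, and let $P_n(X,\beta)$ be the space of stable pairs $\OO_X\to F$ with curve class $\beta$ and $\chi(F)=n$. By \cite[Sections~1 and~2]{PT}, it is open in the stack of complexes with trivial determinant via $E=[\OO_X\to F]$, and $\Ext^i(E,E)_0=0$ for $i\neq1,2$. So it underlies a moduli space of type (D) with $r=1$.

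We translate the operators into the notation of \cite{MOOP,Mo}. There, $\ch_i(\gamma)$ stands for $\pi_*(\ch_i(F-\OO)\gamma)$, so that $\tau_a(\gamma)=-a!\ch_{a+3-p}(\gamma)$ for $\gamma\in H^{p,*}(X)$. We get
\[
R_k\ch_i(\gamma)=\prod_{l=0}^k(i+p-3+l)\cdot\ch_{i+k}(\gamma),\qquad
R_{-1}[\alpha]\ch_i(\gamma)=\ch_{i-1}(\alpha\gamma).
\]
A K\"unneth term of $\Delta_*\td_l(X)$ has holomorphic degrees $p,p'$ with $p+p'=3+l$. For even $l$, exchanging the two factors reverses the sign $(-1)^{3-p}$, so these terms cancel in $T_k=\sum_{a+b=k}T_{a,b}$. Only $\td_1=c_1/2$ and $\td_3=c_1c_2/24$ contribute, and
\begin{align*}
T_k={}&-\frac12\sum_{a+b=k+2}(-1)^{pp'}(a+p-3)!\,(b+p'-3)!\,\ch_a\ch_b(c_1)\\
&+\frac1{24}\sum_{a+b=k}a!\,b!\,\ch_a\ch_b(c_1c_2).
\end{align*}
Here $\ch_a\ch_b(\gamma)$ indicates a sum over the K\"unneth terms of $\Delta_*\gamma$, and terms with the factorial of a negative number are omitted. The symbols $\ch_i(\gamma)$ with $i+p<3$ do no harm. They vanish on test families, and the ideal which they generate is preserved by the operators.

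\begin{cor}\label{pt}
Let $X$ be any smooth projective threefold. For all $n$, $\beta$, $k\geq-1$ and all descendents $D$,
\[
\int_{[P_n(X,\beta)]^\vir}\Big(R_kD+T_kD+(k+1)!\sum_sR_{-1}[\alpha_s]\big(\ch_{k+1}(\alpha'_s)D\big)\Big)=0.
\]
\end{cor}

For simply connected $X$, this is Moreira's conjecture \cite{Mo}, which contains those of \cite{Pa,MOOP}. The Hilbert schemes of curves of Donaldson--Thomas theory \cite{MNOP} are also of type (D) with $r=1$. The same formula holds for them, with $F$ the structure sheaf of the universal subscheme.

\begin{ex}
Let $k=1$ and $D=\ch_2(\gamma_1)\cdots\ch_2(\gamma_l)$ with $\gamma_i\in H^{p_i,*}(X)$. The realization of $\ch_1(\gamma)$ is zero, and that of $\ch_0(\gamma)$ is $-\int_X\gamma$. So on every threefold,
\[
\int\ch_3(c_1)\,D=\sum_ip_i(p_i-1)\int\ch_2(\gamma_1)\cdots\ch_3(\gamma_i)\cdots\ch_2(\gamma_l).
\]
We check this for lines in $\PP^3$ with $n=1$, where the moduli space is the Grassmannian. Let $h$ be the hyperplane class. In terms of Schubert classes, $\ch_2(h^2)=\sigma_1$, $\ch_3(h)=-\frac32\sigma_1$ and $\ch_3(h^2)=-\frac12\sigma_1^2-\sigma_2$. For $D=\ch_2(h^2)^3$, both sides equal $-12$.
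\end{ex}

\subsection{Stable sheaves on surfaces}

On a surface, the conditions on $\Ext$ groups hold for every stable sheaf. We obtain the following, with no restriction on the geometric genus or the irregularity.

\begin{cor}
Let $X$ be a polarized smooth projective surface. Let $M$ be the moduli space of Gieseker stable sheaves with given rank $r>0$, determinant and second Chern class, and assume that there are no strictly semistable sheaves. Then $\int_{[M]^\vir}L_k^{\det}(D)=0$ for all $k\geq-1$ and $D\in\DD$.
\end{cor}

In the absence of obstructions, for instance on a K3 surface, we also learn something about the relations between tautological classes. For quiver moduli, the corresponding statement is due to Lim and Moreira \cite{LM}.

\begin{prop}
Let $M$ be of type \textup{(D)} with $\Ext^2(E,E)_0=0$ at every point. For $k\geq0$, the kernel of the realization $\DD\to H^*(M,\C)$ is stable under the derivation
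\[
R_k-\frac1r\sum_s(-1)^{|\alpha_s|}\,\tau_{k+1}(\alpha'_s)\,R_{-1}[\alpha_s].
\]
\end{prop}

\begin{proof}
Here $M$ is smooth and projective, so $\Fun(\g_0)=H^*(M,\C)$. Lemma~\ref{realize}, applied to test families covering the components of $M$, shows that $D$ is realized by $\widehat D|_{\g_0}$. The vector field $\xi_k-\frac1r\tr(\xi_k)$ takes values in $\g_0$. So it preserves the ideal of functions which vanish on $\g_0$. By Lemma~\ref{derive}, it acts on descendents as the stated derivation.
\end{proof}

\subsection{Verlinde numbers and Segre numbers}

Assume that $H^{p,q}(X)=0$ for $p\neq q$. Let $M$ be a moduli space of type (S) which parametrizes sheaves of class $v\in K(X)$. Its virtual dimension is $n=1-\chi(v,v)$, and we suppose $n\geq0$. For $u\in K(X)$ with $\chi(u,v)=0$, the line bundle $\Theta_u=\det\big(\pi_*\sHom(u,E)\big)^{-1}$ descends to $M$. The class $K=-\pi_*\sHom(u+v,E)$ has rank $n-1$. Hence $c_n(K)$ is unchanged when $E$ is twisted by a line bundle from the base, and it descends as well.

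\begin{cor}\label{sv}
We have $\chi^\vir(M,\Theta_u)=\int_{[M]^\vir}c_n(K)$.
\end{cor}

\begin{proof}
Let $V=\OO_X(-l)$ with $l\gg0$, so that $H=\pi_*\sHom(V,E)$ is a vector bundle of rank $h>0$. The non-zero maps $V\to E$ form a moduli space $P$ of type (P). It is the bundle of lines $\PP(H)$ over $M$, and its universal sheaf is $E\otimes\OO(1)$.

We first integrate the constraints on $P$. For a power series $G=\sum G_{ab}x^ay^b$, put $T[G]=\sum G_{ab}T^V_{a,b}$. Let $f(x)=x+O(x^2)$. Define an endomorphism $f^*$ of the completion of $\DD$ by $f^*\tau_a(\gamma)=\sum_bf_{ab}\tau_b(\gamma)$, where $f(x)^a=\sum_bf_{ab}x^b$. Put
\[
J_f=\exp T\Big[\log\frac{f(y)-f(x)}{y-x}\Big].
\]
Let $f_t=x+t(f-x)$, and write $\partial_tf_t=f_t'\cdot\sum_{k\geq1}g_k(t)x^{k+1}$. We have
\[
R_kT[G]=T\big[(x^{k+1}\partial_x+y^{k+1}\partial_y)G\big],\qquad
L_k^V=R_k+T\Big[\frac{y^{k+1}-x^{k+1}}{y-x}\Big].
\]
The chain rule now gives $\partial_t(J_{f_t}f_t^*D)=\sum_kg_k(t)L_k^V(J_{f_t}f_t^*D)$. By Theorem~\ref{main},
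\begin{equation}\label{change}
\int_{[P]^\vir}J_f\,f^*D=\int_{[P]^\vir}D.
\end{equation}

For $w\in K(X)$, write $H_w=\pi_*\sHom(w,E\otimes\OO(1))$. Take $f=e^x-1$, and let $D$ be the total Chern class of $H_{V-u-v}$, written as a descendent. Then $f^*D=\exp c_1(H_{V-u-v})$. By Grothendieck--Riemann--Roch, $T[e^{y-x}]=-\ch(\TT_P)$. Our assumption on $X$ makes every $\tau_0(\gamma)$ a constant, so $T[y]=c_1(H_{v-V})$. From
\[
\frac{e^y-e^x}{y-x}=e^y\cdot\frac{1-e^{-(y-x)}}{y-x}
\]
we obtain $J_f=\exp c_1(H_{v-V})\cdot\td(\TT_P)$. The left integrand in \eqref{change} is therefore $\ch(\Theta_u)\td(\TT_P)$. By the virtual Riemann--Roch theorem \cite{FG}, its integral is $\chi^\vir(P,\Theta_u)=\chi^\vir(M,\Theta_u)$.

On the right, $H_{V-u-v}=(H+K)\otimes\OO(1)$ has rank $h+n-1$, the virtual dimension of $P$. With $\zeta=c_1(\OO(1))$, its Chern class of that degree is $\sum_ic_i(H+K)\zeta^{h+n-1-i}$. This pushes forward to $\sum_ic_i(H+K)c_{n-i}(-H)=c_n(K)$ on $M$.
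\end{proof}

For Hilbert schemes of points on del Pezzo surfaces, such an equality was suggested by the count of finite Quot schemes in \cite{BGJ} and conjectured by Johnson \cite{Jo}. It led to the Segre--Verlinde correspondence proved by G\"ottsche and Mellit \cite{GM}. Marian has established a version for bundles on curves \cite{Mn}. Corollary~\ref{sv} holds in every rank and is not confined to surfaces. It does not cover the conjecture of G\"ottsche and Kool \cite{GK}, which concerns surfaces of positive geometric genus.

\end{document}
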